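\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}\def\C{{\bf C}}\def\Z{{\bf Z}}\def\N{{\bf N}}\def\F{{\bf F}}
\def\T{{\cal T}}\def\Sg{\Sigma}\def\Lm{\Lambda}
\def\ind{{\rm ind}}\def\Tor{{\rm Tor}}\def\tr{{\rm tr}}\def\Sp{{\rm Sp}}
\def\hb{\hfill$\blacksquare$\medskip}

\title{Exactly $n$ or infinitely many closed characteristics on non-degenerate star-shaped hypersurfaces with cyclic symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $p>2n^2+n$ be a prime modulo which $2$ has odd order. We show that a non-degenerate compact star-shaped hypersurface in $\R^{2n}$ invariant under the $p$-th roots of unity carries exactly $n$ or infinitely many prime closed characteristics. No convexity or index condition is assumed. Thus the non-degenerate contact Hofer--Zehnder conjecture holds on the standard lens space $S^{2n-1}/\Z_k$ for a set of orders $k$ of density one.}
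\end{abstract}

\section{Introduction and main results}

Identify $\R^{2n}$, $n\ge2$, with $\C^n$, and write $J$ for multiplication by $\sqrt{-1}$. Let $\Sg$ be a smooth compact hypersurface, strictly star-shaped with respect to $0$, and let $H$ be the positively $2$-homogeneous function equal to $1/2$ on $\Sg$. A {\it closed characteristic} is a periodic solution on $\Sg$ of
\begin{equation}\dot y=J\nabla H(y).\label{1.1}\end{equation}
It is {\it prime} when taken with its minimal period $T_y$. The set of prime closed characteristics, up to time shift, is denoted by $\T(\Sg)$. We say that $\Sg$ is {\it non-degenerate} if the Floquet multiplier $1$ has algebraic multiplicity two for every iterate of every $y\in\T(\Sg)$. Let $i(y,m)$ be the Maslov-type index of the $m$-th iterate, so that $i(y,m)+1$ is its Conley--Zehnder index. Then $y$ is {\it alternating} if $i(y,2)-i(y,1)$ is odd, and $\Sg$ is {\it dynamically convex} if $i(y,m)\ge n$ for all $y$ and $m$.

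The contact Hofer--Zehnder conjecture, together with the multiplicity conjecture, predicts that
\begin{equation}{}^\#\T(\Sg)=n\qquad\hbox{or}\qquad{}^\#\T(\Sg)=\infty\label{1.2}\end{equation}
(cf.\ \cite{Gur}, \cite{CGG1}).

For $n=2$, H.~Hofer, K.~Wysocki and E.~Zehnder proved (\ref{1.2}) for convex $\Sg$ in \cite{HWZ} of 1998, and the general case was settled in \cite{CGHHL}. For arbitrary $n$, Y.~Long and C.~Zhu obtained $n$ closed characteristics on non-degenerate convex hypersurfaces in \cite{LoZ} of 2002. In \cite{DLLW} of 2018, H.~Duan, H.~Liu, Y.~Long and W.~Wang replaced convexity by a weak index condition, which M.~Abreu and L.~Macarini relaxed further in \cite{AbM} of 2026. In the other direction, B.~G\"urel in \cite{Gur} of 2015 bounded ${}^\#\T(\Sg)$ from above when all indices have the same parity. In \cite{CGG1} of 2024, E.~\c Cineli, V.~Ginzburg and B.~G\"urel proved (\ref{1.2}) for non-degenerate, dynamically convex, centrally symmetric $\Sg$. In \cite{CGG2} of 2026 they removed the symmetry for $n=3$, and obtained the upper bound $2n-3$ in the finite case for all $n\ge3$. For hypersurfaces with a free cyclic symmetry, M.~Abreu, H.~Liu and L.~Macarini found in \cite{ALM} one symmetric closed characteristic, and two under dynamical convexity.

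For $n\ge3$, each of these sharp bounds rests on a hypothesis about the indices of the orbits. We show that a suitable cyclic symmetry makes every such hypothesis unnecessary.

\medskip
{\bf Theorem 1.1.} {\it Let $p>2n^2+n$ be a prime such that $2$ has odd order modulo $p$. Every non-degenerate compact star-shaped hypersurface $\Sg\subset\R^{2n}$ with $e^{2\pi J/p}\Sg=\Sg$ satisfies (\ref{1.2}).}
\medskip

The order condition holds for all primes $p\equiv7\pmod 8$, since $2$ is then a square and $-1$ is not. The reciprocals of these primes have divergent sum. So the integers $k$ in the next statement have density one.

\medskip
{\bf Corollary 1.2.} {\it Suppose that $k$ has a prime factor $p$ as in Theorem 1.1, and let $\Z_k$ act on $S^{2n-1}$ by scalars. Every non-degenerate contact form defining the standard contact structure of $S^{2n-1}/\Z_k$ has exactly $n$ or infinitely many simple closed Reeb orbits.}
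\medskip

The main part of the proof allows general weights and small primes. For an odd prime $p$ and integers $a_j$ prime to $p$, put
$$P={\rm diag}\big(e^{2\pi\sqrt{-1}a_1/p},\dots,e^{2\pi\sqrt{-1}a_n/p}\big).$$
A closed characteristic $y$ is {\it symmetric} if $Py(\R)=y(\R)$.

\medskip
{\bf Theorem 1.3.} {\it Let $\Sg=P\Sg$ be non-degenerate with ${}^\#\T(\Sg)<\infty$. Assume one of the following:

(i) $a_j+2^sa_l\not\equiv0\pmod p$ for all $j,l$ and all $s\ge0$;

(ii) $a_j+a_l\not\equiv0\pmod p$ for all $j,l$, and no symmetric $y\in\T(\Sg)$ is alternating.

\noindent Then $\Sg$ is dynamically convex, all its closed characteristics are symmetric, and $n\le{}^\#\T(\Sg)\le\max\{n,2n-3\}$. In case (ii), ${}^\#\T(\Sg)=n$.}
\medskip

For example, every non-degenerate contact form defining the standard structure of $L(7;1,2,4)$ has three or infinitely many simple closed orbits. We do not settle (\ref{1.2}) without symmetry, nor for primes such as $3$ and $5$ when alternating orbits are present.

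The proof goes as follows. For $g\in\Z_p$, the twisted problem $y(t)=P^gy(0)$ has a cohomological index $\mu_g(t)$ and a defect $\ell_g(t)\ge0$, which measures the failure of perfectness. The Smith inequality gives $\ell_0(pt)\ge\sum_g\ell_g(t)$, while $\ell_0$ is bounded. So the twisted problems are perfect on long time intervals (Lemma 4.2). Averaging the iteration formula over these intervals ties the symmetric orbits to the weights $a_j$, and yields $n$ non-alternating ones (Lemmas 4.3 and 4.4). Near a common period of all orbits, $\mu_0$ then jumps by the largest possible amount $2n$. This forces $\ell_0=0$, and hence dynamical convexity (Lemmas 4.5 and 4.6). Finally, a variance estimate for $\mu_0-\mu_1$ rules out further orbits.

The idea of playing a Smith inequality against an upper bound obtained from products is due to E.~Shelukhin \cite{She}, and its generating function form to S.~Allais \cite{All}. The long intervals on which a bounded invariant is maximal come from \cite{CGG1}. The use of common periods goes back to the common index jump theorem of \cite{LoZ}.

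Below, $\langle\cdot,\cdot\rangle$ is the Euclidean product, $\omega(a,b)=\langle Ja,b\rangle$, and $[a]$ is the integer part of $a$. We use the sawtooth function $\psi(a)=1-2(a-[a])$. It is odd off the integers, has mean zero, and satisfies
\begin{equation}2[a]=2a-1+\psi(a),\qquad\sum_{j=0}^{k-1}\psi\Big(a+\frac jk\Big)=\psi(ka).\label{1.3}\end{equation}
Cohomology has coefficients in $\F_p$, and is \v Cech cohomology for compact sets.

\section{Critical point theory for twisted closed characteristics}

From now on $\Sg=P\Sg$ is non-degenerate, $G=\{P^g\mid g\in\Z_p\}$, and

\medskip
(F) {\bf $\T(\Sg)$ is finite.}
\medskip

We use the generating functions and the cohomological index of \cite{Giv}, \cite{The}, \cite{GKPS} and \cite{All}. Write $\Lm=H^*(BG)=\F_p[w,\eta]/(\eta^2)$, where $\deg w=2$ and $\deg\eta=1$.

Let $E$ be a unitary $G$-module on which $G$ acts freely off $0$. By a {\it function} on $E$ we mean a continuous, $G$-invariant, positively $2$-homogeneous one. It is {\it regular} if it is $C^{1,1}$ and has no non-zero critical point. In the lens space $L(E)=S(E)/G$ let $A(F)$ be the set where $F\le0$, and put
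$$M(F)=\varinjlim_{\kappa\downarrow0}H_G^*\big(E,\{F<\kappa|x|^2\}\big).$$
Restriction to the origin gives $\varrho:M(F)\to\Lm$, and there is an exact sequence
\begin{equation}\cdots\to M^*(F)\stackrel{\varrho}{\to}\Lm^*\to H^*(A(F))\to M^{*+1}(F)\to\cdots.\label{2.1}\end{equation}
Let $\ind(F)$ be the rank of $\Lm\to H^*(A(F))$. Let $\Tor(F)=\ker\varrho$ and $\ell(F)=\dim\Tor(F)$. Thus $\dim H^*(A(F))=\ind(F)+\ell(F)$.

\medskip
{\bf Lemma 2.1.} {\it (i) The image of $\varrho$ is $\Lm^{\ge\ind(F)}$, and $\Tor(F)$ is the $w$-torsion of $M(F)$.

(ii) There are natural maps $M(F)\to M(F')$ for $F\le F'$, restrictions to submodules of $E$, cross products $M(F)\otimes M(F')\to M(F\oplus F')$, and cup products $M(F)\otimes M(F')\to M(F+F'\circ\pi)$ for equivariant linear maps $\pi$. All are compatible with $\varrho$.

(iii) Let $Q$ be an invariant Hermitian form whose maximal non-positive subspaces have real dimension $d(Q)$. Then $M(Q)$ is freely generated by a class $\tau_Q$ with $\varrho(\tau_Q)=w^{d(Q)/2}$. The map $\times\tau_Q:M(F)\to M(F\oplus Q)$ is an isomorphism. So is the restriction of $M(F\oplus Q)$ to the sum of $E$ and an invariant maximal non-positive subspace.

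(iv) A $C^1$-continuous path of regular functions induces an isomorphism of the modules $M$. It is compatible with (ii) as long as the functions involved stay regular. If $F_s$ increases to $F_0$ as $s\downarrow0$, then $M(F_0)=\varinjlim M(F_s)$.

(v) If $F$ is regular, then $\ind(-F)=\dim_\R E-\ind(F)$ and $\ell(-F)=\ell(F)$.}
\medskip

{\bf Proof.} The kernel of $\Lm\to H^*(A(F))$ is a graded ideal stable under the Bockstein map $w^a\eta\mapsto w^{a+1}$, so it equals $\Lm^{\ge\ind(F)}$. The group $H^*(A(F))$ vanishes in high degrees, and $w$ is not a zero divisor in $\Lm$. This gives (i). The products in (ii) exist because a sum can be negative only where one of its terms is.

For (iii), retract the positive subspace of $Q-\kappa|\cdot|^2$ to $0$ and apply the Thom isomorphism to the negative one. Its Euler class is a non-zero multiple of $w^{d(Q)/2}$.

For (iv), functions near a regular $F$ lie between $F-\kappa|x|^2$ and $F+\kappa|x|^2$, and a gradient flow identifies the sublevel sets of all of them. The last assertion is continuity of \v Cech cohomology.

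For (v), use the exact sequence of $(L(E),A(F))$ and the Lefschetz duality between $H^*(L(E),A(F))$ and $H_*(A(-F))$. \hb

Let $\varphi_t$ be the flow of (\ref{1.1}) on $\C^n$. For $|s|\le s_0$, with $s_0$ small, $\varphi_s$ has a generating function $f_s$ defined by
$$\varphi_s(z)-z=J\nabla f_s(v),\qquad v=\tfrac12(z+\varphi_s(z)),\qquad f_s(0)=0.$$
It is invariant, $2$-homogeneous, $C^{1,1}$, and smooth off $0$. Moreover $f_{-s}=-f_s$, and $\partial_sf_s(v)=H(z)\ge h|v|^2$ for a constant $h>0$.

A {\it chain} of length $m$ is a tuple $\sigma=(s_1,\dots,s_m)$ with $|s_k|\le s_0$. Its {\it time} is $\sum s_k$. On the space of sequences in $\C^n$ with $z_{k+m}=P^gz_k$, define
$$\Phi^g_\sigma(z)=\sum_{k=1}^m\Big(\frac12\omega(z_k,z_{k+1})-f_{s_k}(v_k)\Big),\qquad v_k=\frac{z_k+z_{k+1}}2.$$
We always assume that $m$ is odd or $g\ne0$. Then $v_1,\dots,v_m$ are linear coordinates, and
$$\partial\Phi^g_\sigma/\partial v_k=-J(z_{k+1}-z_k)-\nabla f_{s_k}(v_k).$$
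So for a chain of time $t$, the critical points correspond to the solutions of $\varphi_t(z)=P^gz$. We call $t$ {\it regular for $g$} if the only solution is $z=0$, and {\it critical} otherwise.

Write $P^g=e^{2\pi JB_g}$, with $B_g$ diagonal and entries in $(-1/2,1/2)$. For odd $m$, put $x_k=(-1)^{k-1}v_k$ and $X=\sum x_k$. Then $(-1)^{k-1}z_k=z_1-2\sum_{j<k}x_j$ and $(I+P^g)z_1=2X$. Therefore
\begin{equation}\Phi_\sigma^g=\langle\tan(\pi B_g)X,X\rangle-2\sum_{j<k}\omega(x_j,x_k)-\sum_kf_{s_k}(v_k).\label{2.2}\end{equation}

Appending zeros to $\sigma$ replaces $\Phi^g_\sigma$, up to a linear change of variables, by $\Phi^g_\sigma\oplus Q$ with $Q$ a non-degenerate invariant Hermitian form. Indeed, the new function is quadratic in the new variables $v_k$. It has exactly one critical point in them, given by $z_{k+1}=z_k$, and its value there is $\Phi^g_\sigma$. When two zeros are appended to a chain of odd length, (\ref{2.2}) shows that $Q$ has signature zero. Chains of given length and time form a convex set. Hence the following does not depend on $\sigma$.

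\medskip
{\bf Definition 2.2.} {\it If $t$ is regular for $g$, and $\sigma$ has time $t$ and odd length $m$, set}
$$\mu_g(t)=\ind(\Phi^g_\sigma)-mn+2\,\tr B_g,\qquad\ell_g(t)=\ell(\Phi^g_\sigma).$$

Both are locally constant, and $\mu_g$ is non-decreasing. Reversing a chain changes the sign of $\Phi^0$, so $\mu_0(-t)=-\mu_0(t)$ and $\ell_0(-t)=\ell_0(t)$. Let $T_*=\min T_y$. Taking $m=1$ in (\ref{2.2}), we get
\begin{equation}\mu_g(0)=-\sum_{j=1}^n\psi\Big(\frac{ga_j}p\Big)\ \ (g\ne0),\qquad\mu_0(t)=n,\ \ \ell_0(t)=0\ \ (0<t<T_*).\label{2.3}\end{equation}
The form $\Phi^g_{(0,\dots,0)}$ is diagonalized by the modes $z_k=e^{k\phi J}c$, $|\phi|<\pi$, on which it equals $\tan(\phi/2)\sum|v_k|^2$. For $\sigma=(t/m,\dots,t/m)$ with $t>0$ we have
\begin{equation}\Phi^g_\sigma\le\Phi^g_{(0,\dots,0)}-\frac{ht}m\sum|v_k|^2.\label{2.4}\end{equation}
Letting $m\to\infty$ shows that $\mu_g(t)\to\infty$ as $t\to\infty$.

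For $y\in\T(\Sg)$, let $\tau_y>0$ be the least time with $y(\tau_y)=P^{b_y}y(0)$ for some $b_y\in\Z_p$. If $y$ is symmetric, then $b_y\ne0$ and $T_y=p\tau_y$. Otherwise $b_y=0$ and $T_y=\tau_y$. At a critical time $t>0$, the critical set in the lens space consists of circles $C(y,k)$ with
$$t=k\tau_y,\qquad g=kb_y,$$
where $y$ is taken up to the action of $G$. The kernel of the Hessian at such a point $z$ is isomorphic to $\ker(d\varphi_t(z)-P^g)$, which lies in $\ker(d\varphi_{pt}(z)-I)$. So the circles are Morse--Bott non-degenerate. If $C(y,k)$ has Morse index $\lambda$ for a chain of odd length $m$, we put $\iota(y,k)=\lambda-mn+2\,\tr B_g$. The circle is {\it visible} if its negative bundle is orientable. Neither notion depends on the chain.

\medskip
{\bf Lemma 2.3.} {\it Let $t>0$ be critical for $g$.

(i) The jump of $\mu_g$ at $t$ is at most twice the number of visible circles.

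(ii) If $\mu_g$ jumps at $t$, there are circles at time $t$ with $\iota\le\mu_g(t-)$ and with $\iota\ge\mu_g(t+)-2$, whose values $\iota$ lie within $1$ of $\mu_g(t-)$ and of $\mu_g(t+)-1$ respectively.

(iii) If $\ell_g(t-)=\ell_g(t+)=0$, there is at most one visible circle. If there is one, then $\mu_g(t-)=\iota$ and $\mu_g(t+)=\iota+2$.

(iv) If $\sigma\le\sigma'$ have positive regular times, the kernel of $M(\Phi^g_{\sigma'})\to M(\Phi^g_\sigma)$ has dimension at most twice the number of circles between these times.}
\medskip

{\bf Proof.} Increase all entries of a chain of time $t$ at positive rates. Then $\Phi^g$ decreases strictly on the sphere. Let $A_-\subset A_+$ be its sublevel sets just before and just after $t$. They are interleaved with the sets $\{\Phi^g_\sigma\le\pm\epsilon\}$ at time $t$. As $p$ is odd, Morse--Bott theory gives
$$H^*(A_+,A_-)=\bigoplus_{\rm visible}H^{*-\lambda}(S^1),$$
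and $w$ acts by zero on this group. Every class of $\Lm$ which vanishes on $A_-$ but not on $A_+$ comes from it. This proves (i), and the lowest and highest such classes give (ii).

In (iii), $H^*(A_+,A_-)$ is the quotient $\Lm^{\ge\ind_-}/\Lm^{\ge\ind_+}$. Since $w$ kills it, its dimension is at most two. For (iv), increase $\sigma'$ slightly and use the exact sequence of a triple. \hb

{\bf Proposition 2.4.} {\it If $pt$ is regular for $0$, then $t$ is regular for every $g$, and}
\begin{equation}\ell_0(pt)\ge\sum_{g\in\Z_p}\ell_g(t)+\Big|\mu_0(pt)-\sum_{g\in\Z_p}\mu_g(t)\Big|.\label{2.5}\end{equation}

{\bf Proof.} Repeat $p$ times a chain $\sigma$ of time $t$ and odd length $m$, and let $F$ be the resulting function $\Phi^0$. The shift $z_k\mapsto z_{k+m}$ generates a $\Z_p$-action preserving $F$. Its fixed set in the lens space is the disjoint union, over $g$, of the lens spaces $\{z_{k+m}=P^gz_k\}$. On these, $F=p\Phi^g_\sigma$.

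The Smith inequality says that the total $\F_p$-Betti number of the fixed set is at most that of the space (cf.\ Chapter III of \cite{Bre}). Apply it to $A(F)$ and to $A(-F)$. By Lemma 2.1 (v) and $\sum_g\tr B_g=0$, we obtain
$$\ell_0(pt)\pm\mu_0(pt)\ge\sum_g\big(\ell_g(t)\pm\mu_g(t)\big).$$
This is (\ref{2.5}). \hb

In the rest of this section $g=0$, all chains have odd length, and $F_\alpha=\Phi^0_\alpha$. Put $\alpha*\beta=(\alpha,0,\beta)$, and let $u$ be the variable $x_k$ of the inserted zero. By (\ref{2.2}),
\begin{equation}F_{\alpha*\beta}=F_\alpha+F_\beta-2\omega(X_\alpha+u,X_\beta+u).\label{2.6}\end{equation}
So $F_{\alpha*\beta}$ restricts to $F_\alpha\oplus F_\beta$ on each of the subspaces $\{u=-X_\alpha\}$ and $\{u=-X_\beta\}$.

\medskip
{\bf Lemma 2.5.} {\it Let $\alpha$ have regular time $s$. Let $\beta$ have length $m$, and either be the zero chain or have time $\delta\in(0,T_*)$ with $[s,s+\delta]$ regular. Then $M(F_\beta)$ is freely generated by a class $\tau$ with $\varrho(\tau)=w^{(m+1)n/2}$, and the maps
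$$M(F_{\alpha*\beta})\longrightarrow M(F_\alpha\oplus F_\beta)\stackrel{\times\tau}{\longleftarrow}M(F_\alpha)$$
are isomorphisms. The first is the restriction to $\{u=-X_\alpha\}$.}
\medskip

{\bf Proof.} Let $\beta$ be the zero chain. Then $F_\beta$ is a Hermitian form with $d(F_\beta)=(m+1)n$. Its kernel consists of the constant sequences, and $X_\beta$ maps this kernel isomorphically onto $\C^n$. Choose an invariant complement $E'$ of the kernel. As coordinates we take those of $\alpha$, those of $E'$, and $\xi=X_\alpha+u$, $\xi'=X_\beta+u$. Then
$$F_{\alpha*\beta}=F_\alpha\oplus F_\beta|_{E'}\oplus\big(-2\omega(\xi,\xi')\big),$$
and $\{\xi=0\}$ is a maximal non-positive subspace for the last form. So Lemma 2.1 (iii) applies.

In the other case, deform $\beta$ with constant time to $(\delta/m,\dots,\delta/m)$, and then let $\delta\downarrow0$. All three of $F_\beta$, $F_\alpha\oplus F_\beta$ and $F_{\alpha*\beta}$ stay regular for $\delta>0$. Now use Lemma 2.1 (iv). \hb

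Let $\Tor(s)$ denote $\Tor(F_\alpha)$ for a chain $\alpha$ of time $s$. Let $\mu^-(t)$ be the largest integer which is at most $\mu_0(t)$ and has the parity of $n$.

\medskip
{\bf Proposition 2.6.} {\it Let $t<t'$ be regular, with $t'-t<T_*$. Suppose that $0<|s-t|<T_*$ and that $[s,s+t'-t]$ is regular. Then
$$w^j\,\Tor(s)=0,\qquad\hbox{where}\quad2j=2n-\mu^-(-t)-\mu^-(t').$$
In particular, $w^{n+1}\Tor(s)=0$ for every regular $s$.}
\medskip

{\bf Proof.} Take chains $\alpha,\beta,\gamma$ of times $s,-t,t'$, the last two of lengths $m_\beta,m_\gamma$. Let $F=F_{\alpha*\beta*\gamma}$, with inserted variables $u$ and $u'$. Put $U_1=\{u=-X_\alpha\}$ and $U_2=\{u'=-X_\gamma\}$. By (\ref{2.6}),
$$F|_{U_1}=F_\alpha\oplus F_{\beta*\gamma},\qquad F|_{U_2}=F_{\alpha*\beta}\oplus F_\gamma,\qquad F|_{U_1\cap U_2}=F_\alpha\oplus F_\beta\oplus F_\gamma.$$
By Lemma 2.1 (i) and (v), there are classes $c_\beta\in M(-F_\beta)$ and $c_\gamma\in M(-F_\gamma)$ whose images under $\varrho$ are powers of $w$, of degrees $m_\beta n-\mu^-(-t)$ and $m_\gamma n-\mu^-(t')$.

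Let $e\in\Tor(F)$. The class $e|_{U_2}\cup c_\gamma$ is a torsion element of $M(F_{\alpha*\beta}\oplus0)\cong M(F_{\alpha*\beta})$. This module has no torsion, because $0<|s-t|<T_*$. Hence
\begin{equation}e|_{U_1\cap U_2}\cup c_\beta\cup c_\gamma=0.\label{2.7}\end{equation}

On the other hand, Lemma 2.5 gives $e|_{U_1}=e'\times\tau$, where $\deg\tau=(m_\beta+m_\gamma+2)n$. Restrict $\tau$ to the space of $F_\beta\oplus F_\gamma$ and multiply by $c_\beta\cup c_\gamma$. The result lies in the free module $M(0)$ of that space, whose generator $\tau_0$ has degree $2(m_\beta+m_\gamma)n$. Its image under $\varrho$ is a power of $w$. Comparing degrees, it equals $w^j\tau_0$. So (\ref{2.7}) reads $w^je'\times\tau_0=0$. Thus $w^je'=0$, and then $w^je=0$ by Lemma 2.5. Since $\Tor(F)\cong\Tor(s)$, the first assertion follows.

For the second, take $t<s<t'$ very close to $s$. Then $\mu_0(-t)+\mu_0(t')=0$, so $j\le n+1$. \hb

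{\bf Proposition 2.7.} {\it The function $\ell_0$ is bounded on $(0,\infty)$.}
\medskip

{\bf Proof.} Put $C=4\pi/h$. Let $\beta=(C/m,\dots,C/m)$ with $m$ large and odd, and let $o$ be the zero chain of length $m$. By (\ref{2.4}),
$$F_\beta\le Q:=F_o-\frac{4\pi}m\sum|v_k|^2\le F_o.$$
The modes with $\phi=2\pi/m$ and $\phi=4\pi/m$ are positive for $F_o$ and negative for $Q$. So $d(Q)\ge d(F_o)+4n$.

Let $\alpha$ have time $s>0$, with $s$ and $s+C$ regular. The composition
$$M(F_{\alpha*\beta})\to M(F_{\alpha*o})\stackrel{\cong}{\to}M(F_\alpha\oplus F_o)\cong M(F_\alpha)$$
factors through $M(F_\alpha\oplus Q)$. Its image therefore lies in $w^{2n}M(F_\alpha)$. A torsion element of this submodule lies in $w^{2n}\Tor(s)$, which vanishes by Proposition 2.6. Hence $\Tor(F_{\alpha*\beta})$ lies in the kernel of the first map.

By Lemma 2.3 (iv), $\ell_0(s+C)$ is at most twice the number of circles with time in $(s,s+C)$. By (F), this number is bounded independently of $s$. On a bounded interval, $\ell_0$ takes only finitely many values. \hb

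\section{Index iteration theory for twisted closed characteristics}

We need the following properties of the Maslov-type index $i(\gamma)$ of a path $\gamma:[0,\tau]\to\Sp(2n)$ starting at $I$.

\medskip
{\bf Theorem 3.1.} (cf.\ Chapters 5, 6 and 8 of \cite{Lon}) {\it (i) Two non-degenerate paths are homotopic through non-degenerate paths if and only if their indices agree. Multiplication by a loop of unitary matrices adds twice the winding number of its determinant.

(ii) Move the end point of $\gamma$ to $e^{\epsilon J}\gamma(\tau)$, with $|\epsilon|$ small. The index is unchanged for $\epsilon<0$, and grows by $\dim\ker(\gamma(\tau)-I)$ for $\epsilon>0$.

(iii) Suppose that $\gamma(\tau)$ is the identity on a symplectic plane, and has no root of unity as an eigenvalue on the symplectic complement. Then there are $\Delta\in\R$ and irrational numbers $\theta_1,\dots,\theta_r$, with $r\le n-1$ and $\Delta-2\sum\theta_j\in\Z$, such that the iterates satisfy}
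$$i(\gamma,k)+1=k\Delta+\sum_{j=1}^r\psi(k\theta_j),\qquad\forall\,k\in\N.$$

{\bf Lemma 3.2.} {\it For every $y\in\T(\Sg)$ there are $\Delta_y\in\R$ and at most $n-1$ irrational numbers $\theta_{y,j}$ such that
\begin{equation}\iota(y,k)+1=k\Delta_y+\sum_j\psi(k\theta_{y,j}),\qquad\forall\,k\in\N.\label{3.1}\end{equation}
If $k\tau_y=lT_y$, then $\iota(y,k)=i(y,l)$. Moreover, $y$ is alternating if and only if $\iota(y,2)-\iota(y,1)$ is odd.}
\medskip

{\bf Proof.} Let $\gamma(s)=d\varphi_s(y(0))$, $t=k\tau_y$ and $g=kb_y$. We first show that
\begin{equation}\lambda-mn=i\big(e^{-2\pi JB_gs/t}\gamma(s)|_{0\le s\le t}\big).\label{3.2}\end{equation}
For $g=0$ this goes back to \cite{Vit}. The Hessian of $\Phi^g_\sigma$ has the same shape as $\Phi^g_\sigma$, with each $f_{s_k}$ replaced by the quadratic generating function of $d\varphi_{s_k}(z_k)$. Both sides of (\ref{3.2}) thus make sense for arbitrary $m$-tuples of symplectic matrices near $I$, with $\lambda$ the negative index of the form.

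Both sides are locally constant where the form is non-degenerate. Multiply the last matrix by $e^{\epsilon J}$. Then the form decreases in $\epsilon$, strictly on its kernel, so the left side jumps exactly as the right side does in Theorem 3.1 (ii). Their difference is therefore locally constant everywhere. It vanishes when all matrices are $I$, by (\ref{2.2}). This proves (\ref{3.2}).

Put $B=B_{b_y}$, $R=P^{b_y}$ and $\Gamma(s)=e^{-2\pi JBs/\tau_y}\gamma(s)$. From $\gamma(s+\tau_y)=R\gamma(s)R^{-1}\gamma(\tau_y)$ we get $\Gamma(s+\tau_y)=\Gamma(s)\Gamma(\tau_y)$. The matrix $\Gamma(\tau_y)$ fixes $y(0)$ and $\dot y(0)$, and its $p$-th power is $\gamma(p\tau_y)$. So Theorem 3.1 (iii) applies to $\Gamma$. The path in (\ref{3.2}) differs from $\Gamma$ by a unitary loop of winding number $\tr(kB-B_g)$. Hence $\iota(y,k)=i(\Gamma,k)+2k\,\tr B$, which gives (\ref{3.1}).

For $g=0$, (\ref{3.2}) says that $\iota(y,k)=i(y,l)$. Finally, the parity of $i(\Gamma,k)$ is an affine function of $k$, and $T_y/\tau_y$ is odd. This gives the last assertion, where $\iota(y,k)$ is read as the integer $\iota(y,k)-2\,\tr B_{kb_y}$ when its parity is taken. \hb

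{\bf Lemma 3.3.} {\it (i) Let $y$ be symmetric and $p\nmid k$. Then $C(y,k)$ is visible unless $y$ is alternating and $k$ is even, in which case it is not.

(ii) For every $y\in\T(\Sg)$, the circle $C(y,k)$ with $k\tau_y=T_y$ is visible.}
\medskip

{\bf Proof.} (i) Since $kb_y\ne0$, chains of even length are allowed. Use $km_0$ equal entries $\tau_y/m_0$, with $m_0$ large and even. Let $V(s)$ be the negative space of the Hessian at the point $z_j=y(s+j\tau_y/m_0)$, and orient $V(s)$ continuously in $s\in\R$.

The shift $S:z_j\mapsto z_{j+1}$ preserves $\Phi$ and maps $V(s)$ to $V(s+\tau_y/m_0)$. It preserves all the orientations or reverses all of them, so $S^{m_0}$ preserves them. The bundle over $C(y,k)$ is obtained by gluing $V(0)$ to $V(\tau_y)$ by $R=P^{b_y}$. It is thus orientable if and only if $\Theta=R^{-1}S^{m_0}$ preserves the orientation of $V(0)$.

Since $\Theta^k=I$, this holds if and only if the $(-1)$-eigenspace of $\Theta$ in $V(0)$ has even dimension. For odd $k$ this eigenspace is zero. For even $k$ its dimension is the index of the Hessian on $\{z_{j+m_0}=-Rz_j\}$, which does not depend on $k$. Taking $k=2$, it is the difference of the Morse indices of $C(y,2)$ and $C(y,1)$. Appending zeros changes Morse indices by even numbers, so Lemma 3.2 completes the proof of (i).

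(ii) The loop $s\in\R/T_y\Z$ covers the circle an odd number of times, so it suffices to orient the pulled-back bundle. Normalize $T_y=1$. This is the negative bundle of the loop of quadratic forms built from the matrices $\gamma(s+\frac jm)\gamma(s+\frac{j-1}m)^{-1}$. Such a loop is defined for every path $\gamma$, extended by $\gamma(s+1)=\gamma(s)\gamma(1)$, once $m$ is large.

Replace $H''(y(s))$ by $H''(y(s))-\epsilon I$. This increases the forms slightly, so $\gamma$ becomes non-degenerate and the negative bundle stays the same. By Theorem 3.1 (i), we may then deform $\gamma$ through non-degenerate paths to $e^{2\pi JDs}e^{sZ}$, with $D$ an integer diagonal matrix and $Z$ a constant Hamiltonian matrix, since such paths realize every index. For this path, the forms are obtained from a single one by the loop of linear maps $e^{2\pi JDs}$. The bundle is then trivial. \hb

We also need two known results. The second is the arithmetic input of the terminal lemma of \cite{MoS}.

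\medskip
{\bf Theorem 3.4.} (cf.\ \cite{CGG1}, and Theorem A and Section 2.2 of \cite{CGG2}) {\it Let $\Sg$ be non-degenerate and dynamically convex, with $\T(\Sg)$ finite. Then exactly $n$ elements of $\T(\Sg)$ are non-alternating, and at most $\max\{0,n-3\}$ are alternating. The ratio of the periods of any two distinct elements is irrational.}
\medskip

{\bf Lemma 3.5.} {\it Let $\nu:\Z_p^\times\to\R$ satisfy $\sum_c\nu(c)\psi(gc/p)=0$ for all $g\ne0$. Then $\nu(c)=\nu(-c)$ for all $c$.}
\medskip

{\bf Proof.} For an odd Dirichlet character $\chi$ modulo $p$, we have $\sum_g\chi(g)\psi(g/p)=-2B_{1,\chi}\ne0$ (cf.\ Chapter 4 of \cite{Was}). So the Fourier transform of $\nu$ on $\Z_p^\times$ vanishes at every odd character. \hb

\section{Proof of the main theorems}

We proceed in two steps. Identities involving $\mu_g(t)$ or $\ell_g(t)$ are always meant at regular times.

\medskip
{\bf Step A:} {\it Dynamical convexity and the proof of Theorem 1.3.}
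\medskip

{\bf Theorem 4.1.} {\it Under the hypotheses of Theorem 1.3, $\Sg$ is dynamically convex.}
\medskip

By Proposition 2.7, $\ell_0$ attains a maximum $\ell^*$ on $(0,\infty)$. Choose a bounded open interval $I_0\subset(0,\infty)$ on which $\ell_0=\ell^*$, and put $I_a=p^aI_0$.

\medskip
{\bf Lemma 4.2.} {\it For all $a\ge0$ and $t\in I_a$ we have}
\begin{equation}\ell_0(t)=\ell^*,\qquad\ell_g(t)=0\ \ (g\ne0),\qquad\mu_0(pt)=\sum_{g\in\Z_p}\mu_g(t).\label{4.1}\end{equation}

{\bf Proof.} All the functions are locally constant, so we may assume that every $p^bt$, $b\in\Z$, is regular for $0$. If $\ell_0(t)=\ell^*$, then (\ref{2.5}) and the maximality of $\ell^*$ give $\ell_0(pt)=\ell^*$, together with the other two identities. Now use induction on $a$. \hb

Let ${\cal S}$ be the set of symmetric elements of $\T(\Sg)$, and let $q$ be the number of non-alternating ones among them. For $y\in{\cal S}$, define a linear phase $u_y$ and an integer $d_y$ with $0<|d_y|<p/2$ by
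$$\begin{array}{lll}u_y(t)=t/T_y,&b_yd_y\equiv1\pmod p,&\hbox{if $y$ is non-alternating,}\\[2pt]u_y(t)=t/(2T_y)+1/2,&2b_yd_y\equiv1\pmod p,&\hbox{if $y$ is alternating.}\end{array}$$
By Lemma 3.3 (i), for $g\ne0$ the orbit $y$ gives a visible circle at time $t>0$ exactly when $u_y(t)-gd_y/p\in\Z$. Put
$$\rho=2\sum_{y\in{\cal S}}\dot u_y,\qquad S_g(t)=\sum_{y\in{\cal S}}\psi\Big(u_y(t)-\frac{gd_y}p\Big),\qquad g\in\Z_p.$$
For $g\ne0$, let $N_g(t)$ be the number of visible circles with time in $(0,t]$. By (\ref{1.3}) and Lemma 2.3 (i),
\begin{equation}\mu_g(t)-\mu_g(0)\le2N_g(t)=\rho t+S_g(t)-S_g(0).\label{4.2}\end{equation}
Since $\mu_g(t)\to\infty$, we have $\rho>0$.

\medskip
{\bf Lemma 4.3.} {\it Let $g\ne0$. Then $\mu_g(0)=S_g(0)$. For all large $a$,
\begin{equation}\mu_g(t)=\mu_g(0)+2N_g(t)=\rho t+S_g(t),\qquad t\in I_a,\label{4.3}\end{equation}
and $\mu_g(t)\ge\rho t-n$ for all $t\in I_a$ before the last jump of $\mu_g$ in $I_a$.}
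\medskip

{\bf Proof.} By Lemma 4.2 and Lemma 2.3, the difference $\mu_g(0)+2N_g(t)-\mu_g(t)$ is constant on $I_a$. By (\ref{4.2}) it is an integer $\nu_{g,a}\ge0$. So on $I_a$,
$$\mu_g(t)=\rho t+S_g(t)+\beta_{g,a},\qquad\beta_{g,a}=\mu_g(0)-S_g(0)-\nu_{g,a}.$$

{\bf Claim.} {\it $\beta_{g,a}\to0$ as $a\to\infty$.}

Let $t_1<\dots<t_N$ be the jumps of $\mu_g$ in $I_a$. Each is of the form $t_i=k\tau_y$ for exactly one visible circle $C(y,k)$. Lemma 2.3 (iii) and (\ref{3.1}) give
\begin{equation}\beta_{g,a}+S_g(t_i-)+1=k(\Delta_y-\rho\tau_y)+\sum_j\psi(k\theta_{y,j}).\label{4.4}\end{equation}
Every $y\in{\cal S}$ has visible circles near both ends of $I_a$, and the length of $I_a$ tends to infinity. The left side of (\ref{4.4}) varies by a bounded amount on $I_a$. Hence $\Delta_y=\rho\tau_y$ for all $y\in{\cal S}$.

For fixed $y$, the values of $k$ in (\ref{4.4}) form a long arithmetic progression with difference $p$ or $2p$. The $\theta_{y,j}$ are irrational. By uniform equidistribution, the right sides of (\ref{4.4}) add up to $o(N)$.

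Between jumps, $S_g$ decreases at the rate $\rho$, and each jump equals $2$. Following $S_g^2$ along the interval, we find
$$S_g(t_N+)^2-S_g(t_1-)^2=4\sum_{i=1}^N\big(S_g(t_i-)+1\big)-2\rho\int_{t_1}^{t_N}S_g\,dt.$$
The left side is bounded. So is the integral, since $S_g$ is a finite sum of periodic functions of mean zero. Summing (\ref{4.4}) therefore gives $N\beta_{g,a}=o(N)+O(1)$, and the Claim follows.

Both $\mu_g(0)$ and $S_g(0)$ are odd in $g$. Thus
$$\nu_{g,a}+\nu_{-g,a}=-\beta_{g,a}-\beta_{-g,a}\to0,$$
and so $\nu_{g,a}=0$ for large $a$. Then $\beta_{g,a}=\mu_g(0)-S_g(0)$ does not depend on $a$, so it vanishes. This proves (\ref{4.3}). Finally, (\ref{4.4}) now gives $S_g(t_i-)\ge-n$, and $S_g$ decreases between jumps. \hb

{\bf Lemma 4.4.} {\it We have $q\ge n$.}
\medskip

{\bf Proof.} By (\ref{1.3}), $\psi(a+\frac12)=\psi(2a)-\psi(a)$. In view of (\ref{2.3}), the identity $\mu_g(0)=S_g(0)$ becomes
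$$\sum_{j=1}^n\psi\Big(\frac{ga_j}p\Big)=\sum_{\rm non\mbox{-}alt.}\psi\Big(\frac{gd_y}p\Big)+\sum_{\rm alt.}\Big(\psi\Big(\frac{2gd_y}p\Big)-\psi\Big(\frac{gd_y}p\Big)\Big),\qquad\forall\,g\ne0,$$
with sums over ${\cal S}$. By Lemma 3.5, every odd function $\chi$ on $\Z_p^\times$ satisfies
\begin{equation}\sum_{j=1}^n\chi(a_j)=\sum_{\rm non\mbox{-}alt.}\chi(d_y)+\sum_{\rm alt.}\big(\chi(2d_y)-\chi(d_y)\big).\label{4.5}\end{equation}
Let $W=\{2^sa_j\mid s\ge0,\ 1\le j\le n\}$ in case (i) of Theorem 1.3, and $W=\{a_1,\dots,a_n\}$ in case (ii). In both cases $W\cap(-W)=\emptyset$. Take $\chi=1$ on $W$, $\chi=-1$ on $-W$, and $\chi=0$ elsewhere.

The last sum in (\ref{4.5}) vanishes. In case (i) this is because $\chi(2c)=\chi(c)$, and in case (ii) the sum is empty. Hence $n\le q$. \hb

{\bf Lemma 4.5.} {\it We have $q=n$. Moreover, there are intervals $K_a\subset I_a$, defined for large $a$ and with lengths tending to infinity, on which (\ref{4.3}) holds, $\mu_g(t)\ge\rho t-n$ for $g\ne0$, and}
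\begin{equation}\mu_0(t)=\rho t+S_0(t),\qquad|\mu_0(t)-\rho t|\le n,\qquad\mu_0(t)\equiv n\pmod2.\label{4.6}\end{equation}

{\bf Proof.} Since $p$ is odd, $pu_y(t)-u_y(pt)\in\Z$. So (\ref{1.3}) gives $\sum_gS_g(t)=S_0(pt)$. Put $\zeta(t)=\mu_0(t)-\rho t-S_0(t)$. By (\ref{4.1}) and (\ref{4.3}), $\zeta(pt)=\zeta(t)$ on $I_a$ for all $a\ge a_0$, say.

By (\ref{1.3}), $\rho t+S_0(t)$ equals $\sum_{y\in{\cal S}}(2[u_y(t)]+1)$ minus the number of alternating elements of ${\cal S}$. This is an integer-valued step function with the parity of $q$, and it jumps only at critical times. So $\zeta$ is a constant $\zeta_0$ on some open interval $I'\subset I_{a_0}$, and hence on every $p^{a-a_0}I'$. Let $K_a$ be the middle third of $p^{a-a_0}I'$.

Let $t\in K_a$, with $a$ large. Let $t_-<t<t_+$ be the nearest jumps of $\mu_0$. They lie within a bounded distance of $t$. By Lemma 2.3 (ii), there are circles $C(y_\pm,k_\pm)$ at the times $t_\pm$ with
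$$\iota(y_+,k_+)\le\mu_0(t)\le\iota(y_-,k_-)+2,$$
and both indices are within $2$ of $\mu_0(t)=\rho t+O(1)$. By (\ref{3.1}) and (F), this forces $\Delta_{y_\pm}=\rho\tau_{y_\pm}$ when $a$ is large. Using (\ref{3.1}) again, we obtain
$$\rho t_+-n\le\mu_0(t)\le\rho t_-+n.$$
Thus $|S_0(t)+\zeta_0|\le n$ on $K_a$.

Given $\epsilon>0$, consider the times $T$ with
\begin{equation}{\rm dist}(T,2T_y\Z)<\epsilon/2,\qquad\forall\,y\in\T(\Sg).\label{4.7}\end{equation}
They form a relatively dense set. So for large $a$ there is such a $T$ with $[T-\epsilon,T+4\epsilon]\subset K_a$. A non-alternating $y$ contributes $\pm1+O(\epsilon)$ to $S_0(T\pm\epsilon)$, and an alternating one contributes $O(\epsilon)$. Letting $\epsilon\to0$ gives $q+|\zeta_0|\le n$. By Lemma 4.4, $q=n$ and $\zeta_0=0$. The assertions for $g\ne0$ follow from Lemma 4.3. \hb

{\bf Lemma 4.6.} {\it We have $\ell_0(t)=0$ for all regular $t>0$.}
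\medskip

{\bf Proof.} Take $5\epsilon<T_*$, and choose $T$ as in (\ref{4.7}) with $[T-\epsilon,T+4\epsilon]\subset K_a$. Every critical time for $0$ in this interval lies within $\epsilon/2$ of $T$. By (\ref{4.6}) and $q=n$,
$$\mu_0(T+\epsilon)-\mu_0(T-\epsilon)=2n,$$
and both values have the parity of $n$.

Apply Proposition 2.6 with $t=T-\epsilon$, $t'=T+\epsilon$ and $s=T+2\epsilon$. We have $\mu^-(-t)+\mu^-(t')=2n$, so $j=0$. Hence $\ell_0(s)=0$. But $s\in I_a$, so $\ell^*=0$ by Lemma 4.2. \hb

{\bf Proof of Theorem 4.1.} Let $y\in\T(\Sg)$. Its circle at time $T_y$ is visible by Lemma 3.3 (ii). By Lemmas 4.6, 2.3 (iii) and 3.2, together with (\ref{2.3}),
$$i(y,1)=\mu_0(T_y-)\ge n.$$
Since $\psi(a+b)\ge\psi(a)+\psi(b)-1$, formula (\ref{3.1}) gives
$$i(y,l+1)\ge i(y,l)+i(y,1)+1-(n-1)>i(y,l).$$
So $i(y,l)\ge n$ for all $l$. \hb

{\bf Proof of Theorem 1.3.} By Theorem 4.1 we may apply Theorem 3.4, which gives the bounds on ${}^\#\T(\Sg)$. It also shows that distinct prime closed characteristics have distinct periods. Since $Py$ and $y$ have the same period, every $y$ is symmetric. In case (ii) none is alternating, and so ${}^\#\T(\Sg)=n$. \hb

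{\bf Step B:} {\it Exclusion of further orbits and the proof of Theorem 1.1.}
\medskip

{\bf Proof of Theorem 1.1.} Assume (F), and take $P=e^{2\pi J/p}$, so that all $a_j=1$. Since $2$ has odd order modulo $p$, no power of $2$ is congruent to $-1$. So case (i) of Theorem 1.3 applies. Thus ${\cal S}=\T(\Sg)$ has at least $n$ elements. By Theorem 3.4, the slopes $\dot u_y$ have pairwise irrational ratios.

Here $\tr B_1=n/p$. By (\ref{2.2}), $\Phi^1_\sigma=\Phi^0_\sigma+\tan(\pi/p)|X|^2\ge\Phi^0_\sigma$. Consequently
$$D(t):=\frac12\big(\ind(\Phi_\sigma^0)-\ind(\Phi_\sigma^1)\big)=\frac{\mu_0(t)-\mu_1(t)}2+\frac np\ge0,$$
where $\sigma$ has time $t$ and odd length.

On $K_a$, the number $D(t)$ is an integer. Indeed, $\mu_0(t)\equiv n\pmod 2$ by (\ref{4.6}), and $\mu_1(t)-2n/p=-n+2N_1(t)$ by (\ref{2.3}) and (\ref{4.3}). Lemma 4.5 gives $D\le n+n/p$ there. Hence
\begin{equation}0\le D(t)\le n,\qquad t\in K_a.\label{4.8}\end{equation}
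By (\ref{4.3}), (\ref{4.6}) and (\ref{1.3}), on $K_a$ we also have
\begin{equation}D(t)=\frac np+\frac{S_0(t)-S_1(t)}2=\frac{n-\sum_yd_y}p+\sum_y{\rm sign}(d_y)\,{\bf1}_y(t).\label{4.9}\end{equation}
Here ${\bf1}_y(t)=\big|[u_y(t)]-[u_y(t)-d_y/p]\big|$ is the indicator function of a periodic set of density $e_y=|d_y|/p<1/2$.

We take means over $K_a$ and let $a\to\infty$. By the Kronecker--Weyl theorem, ${\bf1}_y{\bf1}_{y'}$ has mean $e_ye_{y'}$ for $y\ne y'$. So $D$ has mean $n/p$ and variance $\sum_ye_y(1-e_y)$. By (\ref{4.8}), the mean of $D^2$ is at most $n^2/p$. Therefore
\begin{equation}\sum_y|d_y|\le2n^2.\label{4.10}\end{equation}
The first term on the far right of (\ref{4.9}) is an integer. By (\ref{4.10}), its absolute value is at most $(2n^2+n)/p<1$. Thus
\begin{equation}\sum_yd_y=n.\label{4.11}\end{equation}

Suppose that $d_{y'}<0$ for some $y'$. Then $D\ge0$ forces ${\bf1}_{y'}\le\sum_{y\ne y'}{\bf1}_y{\bf1}_{y'}$. Taking means and using (\ref{4.10}), we get
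$$e_{y'}\le e_{y'}\sum_ye_y\le\frac{2n^2}p\,e_{y'}<e_{y'},$$
a contradiction. So $d_y\ge1$ for every $y$. Now (\ref{4.11}) gives ${}^\#\T(\Sg)\le n$, and hence ${}^\#\T(\Sg)=n$. \hb

{\bf Proof of Corollary 1.2.} The contact form lifts to the restriction of the Liouville form to a non-degenerate $\Z_k$-invariant star-shaped hypersurface $\Sg$. Its simple closed Reeb orbits correspond to the $\Z_k$-orbits in $\T(\Sg)$. If there are finitely many, then ${}^\#\T(\Sg)=n$ by Theorem 1.1. These $n$ closed characteristics have distinct periods by Theorems 4.1 and 3.4, so $\Z_k$ preserves each of them. Hence there are exactly $n$ simple closed Reeb orbits. \hb

\end{document}
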